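\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb E}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\cL{\mathcal L}
\newcommand\cE{\mathcal E}
\newcommand\cV{\mathcal V}
\newcommand\cB{\mathcal B}
\newcommand\bG{\mathbf G}
\newcommand\bH{\mathbf H}
\newcommand\nf{\operatorname{nf}}
\newcommand\tr{\operatorname{tr}}
\def\cc{\curvearrowright}

\begin{document}
\title{Sparse generating sets and pointwise ergodic theorems for word metrics on linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every infinite finitely generated linear group with no infinite solvable normal subgroup has a word metric whose spheres and balls satisfy the pointwise ergodic theorem in $L^p$, $p>1$, for all probability-measure-preserving actions. The convergence is exponentially fast whenever the action has a spectral gap. The result covers lattices in semisimple Lie groups of any rank. The proof rests on the fact that, once enough generic elements are added to a generating set, the words which a geodesic can bypass become exponentially rare.
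\end{abstract}

\section{Introduction}

\subsection{Ergodic theorems for word metrics}

Let $\Gamma$ be a group with a finite symmetric generating set $S$, where $e\notin S$. We write $S_n$ for the sphere of radius $n$ in the word metric, and $\sigma_n$, $\beta_n$ for the uniform probability measures on the sphere and the ball of radius $n$. Given a probability-measure-preserving (pmp) action $\Gamma\cc(X,\mu)$ and a finitely supported function $\zeta$ on $\Gamma$, put
$$\pi_X(\zeta)f=\sum_{g\in\Gamma}\zeta(g)\,f\circ g^{-1}.$$
We define $\pi(\zeta)$ in the same way for any unitary representation $\pi$.

\begin{defn}
Let $\{\zeta_n\}$ be a sequence of probability measures on $\Gamma$.
\begin{enumerate}
\item The sequence is {\em pointwise ergodic in $L^p$} if, for all pmp actions and all $f\in L^p(X,\mu)$, the averages $\pi_X(\zeta_n)f$ tend almost everywhere to $\EE[f|\Gamma]$, the conditional expectation of $f$ given the invariant sets.
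\item It satisfies the {\em strong $L^p$ maximal inequality} if $\|\sup_n\pi_X(\zeta_n)|f|\,\|_p\le C_p\|f\|_p$, with $C_p$ independent of the action and of $f$.
\end{enumerate}
A unitary representation $\pi$ has a {\em spectral gap} $\gamma>0$ if $\langle\pi(\sigma_1)v,v\rangle\le(1-\gamma)\|v\|^2$ for all $v$ orthogonal to the invariant vectors. Property (T) says that one $\gamma$ serves for all $\pi$.
\end{defn}

The question of whether averages over word-metric balls obey an ergodic theorem goes back to Arnold and Krylov \cite{AK}. It is the discrete case of the ball averaging problem in Nevo's survey \cite{Ne05}. The answer is positive for groups of polynomial growth \cite{Te,Br,Ne05}. Up to parity, it is also positive for free groups \cite{Ne94,NS,Bu,BN1} and for Fuchsian groups with suitable geometric generators \cite{BKS}. For general hyperbolic groups there are results for mixing actions \cite{FN} and for Ces\`aro means \cite{BKK,PS}. Bowen and Nevo \cite{BN2} gave a general construction of pointwise ergodic sequences from cocycles on amenable equivalence relations. For negatively curved groups it produces weighted averages supported on annuli \cite{BN3}.

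For lattices in semisimple groups, Gorodnik and Nevo \cite{GN} proved ergodic theorems for balls defined by a metric or a norm on the ambient group. Word metrics are a different matter, unless they come from the ambient geometry, as for certain lattices acting on buildings (see \cite{Ne05}). We know of no published ergodic theorem, valid in all actions, for the balls of any word metric on a lattice in a real simple Lie group of higher rank.

Our purpose is to prove such a theorem for these lattices, and in fact for all linear groups of semisimple type, discrete or not, over any field.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be an infinite finitely generated linear group in which every solvable normal subgroup is finite. Every finite subset of $\Gamma\setminus\{e\}$ is contained in a finite symmetric generating set $S$ with the following properties.
\begin{enumerate}
\item There are $c>0$ and $\lambda>1$ such that $|S_n|=c\lambda^n(1+O(2^{-n}))$.
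\item In every unitary representation $\pi$, the operators $\pi(\sigma_n)$ converge strongly to the projection $P_\pi$ onto the invariant vectors. If $\pi$ has a spectral gap $\gamma$, then $\|\pi(\sigma_n)-P_\pi\|\le C\theta^n$, where $C$ and $\theta<1$ depend only on $S$ and $\gamma$.
\item For $1<p<\infty$, the sequence $\{\sigma_n\}$ satisfies the strong $L^p$ maximal inequality and is pointwise ergodic in $L^p$.
\item If $L^2(X,\mu)$ has a spectral gap $\gamma$ and $1<p<\infty$, then there are $C$ and $\theta<1$, depending only on $S,\gamma,p$, such that
$$\Big\|\sup_n\theta^{-n}\big|\pi_X(\sigma_n)f-\EE[f|\Gamma]\big|\Big\|_p\le C\|f\|_p .$$
\end{enumerate}
Statements 2--4 also hold for the ball averages $\beta_n$.
\end{theorem}

The averages are uniform, no Ces\`aro means are taken, and the radius runs through all the integers. In this generality the generating set has to be chosen: the conclusion fails for some generating sets of groups in the class (\S\ref{sec:choice}). We do not decide whether it holds for a prescribed generating set of a given lattice.

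\subsection{From projective geometry to ergodic averages}

We now outline the proof and indicate where its ingredients come from.

\subsubsection{Critical words}
Call a word {\em critical} if some geodesic with the same endpoints avoids all of its interior vertices. In a higher rank lattice, flats allow a geodesic to run far from a given path for a long time, so we cannot expect to describe the geodesics by a finite automaton. We ask only that critical words be exponentially rare, and call such a generating set {\em sparse}. Theorem \ref{thm: sparse} says that sparseness and an odd relation imply all the conclusions of Theorem \ref{thm:main}, in any group.

\subsubsection{Inverting the growth series}
For a sparse generating set, the inverse of the series $\sum_n 1_{S_n}z^n$ in the group ring is a small self-adjoint perturbation of $1-z1_S$. We obtain this from the cluster method of Goulden and Jackson \cite{GJ}. Subshifts with few forbidden words have been studied by Pavlov \cite{Pa}, among others. The new point here is that the perturbation is small relative to the Dirichlet form of the generators. This gives a resolvent estimate in every unitary representation, with or without a spectral gap.

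\subsubsection{The maximal inequality}
Two words which end in the same way are related by a finite equivalence relation, and these relations increase with the length of the part which may differ. Averaging over their classes gives a reverse martingale. The use of this martingale to control spheres is due to Bufetov \cite{Bu}, following Rota \cite{Ro}, and is closely related to the horospherical averages of \cite{BN1,BN2}. In our setting it controls only those elements which can be cut safely near the middle. The others are handled by H\"older's inequality.

\subsubsection{Generic elements}
To make a generating set sparse we add many contracting elements in general position, in the spirit of Tits \cite{Ti} and Abels, Margulis and Soifer \cite{AMS}. Large Schottky sets are used for actions on hyperbolic spaces by Gou\"ezel \cite{Go}, and to build generating sets of mapping class groups by Choi \cite{Ch}. (For counting in acylindrically hyperbolic groups with arbitrary generators, see \cite{DY}.) Our substitute for hyperbolicity is the following observation. Suppose that two paths head for the same point of projective space from different group elements. Then, however far apart these elements are, the next letter of one of the two paths is determined up to boundedly many choices. Pairs of disjoint paths with common endpoints are therefore rare.

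\medskip
{\bf Organization}. In \S\ref{sec:critical} we define critical words and sparse generating sets. In \S\ref{sec:ergodic} we prove the ergodic theorems for sparse generating sets. In \S\ref{sec:pingpong} we derive sparseness from a ping-pong condition, and in \S\ref{sec:linear} we verify this condition for linear groups and prove Theorem \ref{thm:main}. Examples are given in \S\ref{sec:examples}.

\section{Critical words}\label{sec:critical}

Put $q=|S|$. A word $x=x_1\cdots x_n$ in the alphabet $S$ has length $|x|=n$, value $\bar x\in\Gamma$, and inverse word $x^{-1}=x_n^{-1}\cdots x_1^{-1}$. Its {\em vertices} are the elements $\overline{x_1\cdots x_t}$, $0\le t\le n$, and those with $0<t<n$ are {\em interior}. It is {\em geodesic} if $\bar x\in S_n$.

Fix an order on $S$. The {\em normal form} $\nf(g)$ is the lexicographically first geodesic word with value $g$. Let $\cL_n$ be the set of normal forms of length $n$, so that $|\cL_n|=|S_n|$. Subwords of normal words are normal. (Subwords always consist of consecutive letters.)

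\begin{defn}
A word $x$ of length at least $2$ is {\em critical} if there is a geodesic word $x'$ with the same value such that no interior vertex of $x$ is a vertex of $x'$.
\end{defn}

\begin{defn}
The generating set $S$ is {\em $\delta$-sparse} if, for all $n\ge2$, $1\le i\le n$ and $s\in S$, the number of critical words of length $n$ with $x_i=s$ is at most $\delta^nq^{n-1}$.
\end{defn}

A $\delta$-sparse set has at most $(\delta q)^n$ critical words of length $n$. Since $ss^{-1}$ is critical, it also satisfies $q\ge\delta^{-2}$.

\begin{lemma}\label{lem:critical}
\begin{enumerate}
\item A word which is not normal, but whose proper subwords are all normal, is critical.
\item Let $u$ be a word and $\eta$ a normal word. Suppose that there is no critical word $yy'$ with $y$ a nonempty suffix of $u$ and $y'$ a nonempty prefix of $\eta$. Then $\nf(\bar u)\eta$ is normal.
\end{enumerate}
\end{lemma}

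\begin{proof}
Let $x$ be as in the first statement. Letters are normal, so $|x|\ge2$. If $x'=\nf(\bar x)$ passed through an interior vertex of $x$, that vertex would cut both words into two normal words with the same respective values. This would force $x=x'$.

For the second statement it suffices to show that every geodesic $x'$ from $e$ to $\bar u\bar\eta$ passes through $\bar u$. Suppose that $x'$ does not. Along the path $u\eta$, take the last vertex before the junction which lies on $x'$, and the first vertex after the junction which lies on $x'$. A segment of $x'$ is a geodesic joining these two vertices. Hence the subword of $u\eta$ between them is critical, contrary to the hypothesis.
\end{proof}

\section{Ergodic theorems for sparse generating sets}\label{sec:ergodic}

\subsection{Statement of Theorem \ref{thm: sparse}}

\begin{theorem}\label{thm: sparse}
There is an absolute constant $\delta_0>0$ with the following property. Let $S$ be a $\delta_0$-sparse generating set of a group $\Gamma$, and suppose that some word of odd length has value $e$. Then statements 1--4 of Theorem \ref{thm:main} hold for $S$, and 2--4 hold for balls as well as for spheres.
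\end{theorem}

\subsection{Proof of Theorem \ref{thm: sparse}}

Throughout the proof $S$ is $\delta$-sparse, $\delta$ is smaller than a suitable absolute constant, and $\epsilon=8\sqrt\delta$. Implied constants are absolute.

\subsubsection{The growth series}

\begin{lemma}\label{lem:cluster}
There are real numbers $\kappa(x)$, indexed by nonempty words and equal to $1$ on letters, such that the elements $E_n=q^{-n}\sum_{|x|=n}\kappa(x)\bar x$ of $\RR[\Gamma]$ are symmetric under inversion, and
\begin{equation}\label{eq:series}
\sum_{n\ge0}q^{-n}1_{S_n}z^n=\cE(z)^{-1},\qquad\text{where}\quad \cE(z)=1-\sum_{n\ge1}E_nz^n .
\end{equation}
Moreover, for $n\ge2$, $1\le i\le n$ and $s\in S$,
\begin{equation}\label{eq:cond}
q^{-n}\sum_{|x|=n,\ x_i=s}|\kappa(x)|\le\epsilon^n/q .
\end{equation}
In particular $E_1=\sigma_1$, and $\|E_n\|_1\le\epsilon^n$ for $n\ge2$.
\end{lemma}

\begin{proof}
An {\em obstruction} in a word $x$ is an interval of positions which carries a non-normal word all of whose proper subwords are normal. Distinct obstructions begin at distinct positions, so there are at most $|x|$ of them. The sum of $(-1)^{|\mathcal I|}$ over all sets $\mathcal I$ of obstructions is $1$ if $x$ is normal, and $0$ otherwise.

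Let $\kappa(x)$ be the same sum, restricted to those $\mathcal I$ for which every two consecutive positions lie in a common member of $\mathcal I$. For a general $\mathcal I$, cut $x$ between any two consecutive positions which do not lie in a common member. This shows that the indicator of normality of $x$ is the sum of $\kappa(x^1)\cdots\kappa(x^k)$ over all factorizations $x=x^1\cdots x^k$. Passing to values gives (\ref{eq:series}). The coefficients of the left side of (\ref{eq:series}) are fixed by the anti-automorphism $g\mapsto g^{-1}$ of $\RR[\Gamma]$, hence so are the $E_n$.

Let $|x|=n\ge2$ and $\kappa(x)\ne0$. Then $|\kappa(x)|\le2^n$, and the obstructions cover all the positions. A minimal subcover is the union of two families of disjoint intervals, and one of the two has total length at least $n/2$. There are at most $4^n$ families of disjoint intervals. By Lemma \ref{lem:critical} obstructions carry critical words. So, by sparseness, a given family of total length at least $n/2$ occurs for at most $\delta^{n/2}q^{n-1}$ words with $x_i=s$. This proves (\ref{eq:cond}).
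\end{proof}

Let $m_n=q^{-n}\sum_{|x|=n}\kappa(x)$ and $P(z)=1-\sum m_nz^n$. Thus $m_1=1$, and $|m_n|\le\epsilon^n$ for $n\ge2$. The function $P$ has a real zero $z_0=1+O(\epsilon^2)$, and $P(z)=(z_0-z)Q(z)$ with $Q(z)=1+O(\epsilon^2)$ on $|z|\le3$. Hence $1/Q(z)=\sum c_kz^k$, with $c_0=1+O(\epsilon^2)$ and $c_k=O(\epsilon^23^{-k})$ for $k\ge1$.

Put $\lambda=q/z_0\ge q/2$. Applying the trivial representation to (\ref{eq:series}) gives
$$|S_n|=\lambda^nz_0^{-1}\sum_{k\le n}c_kz_0^k .$$
This proves statement 1. It also gives the upper bound in
\begin{equation}\label{eq:growth}
\lambda^n\le|S_n|\le2\lambda^n\qquad(n\ge0).
\end{equation}
The lower bound follows from statement 1 and the inequality $|S_{nk}|\le|S_n|^k$.

\subsubsection{The resolvent estimate}

\begin{lemma}\label{lem:resolvent}
There is $c_S>0$ such that, for every unitary representation $\pi$, every unit vector $v$ and all $|z|\le z_0$,
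$$|\langle\pi(\cE(z))v,v\rangle|\ge c_S\big(|z-z_0|+1-\langle\pi(\sigma_1)v,v\rangle\big).$$
\end{lemma}

\begin{proof}
Put $e_n=\langle\pi(E_n)v,v\rangle$ and $P_v(z)=1-\sum e_nz^n$. The $e_n$ are real because $E_n$ is symmetric. We have $|e_1|\le1$, and $|e_n|\le\epsilon^n$ for $n\ge2$.

For either choice of sign,
$$m_n-(\pm1)^ne_n=\frac1{2q^n}\sum_{|x|=n}\kappa(x)\,\|(\pm1)^n\pi(\bar x)v-v\|^2,$$
and $\|(\pm1)^n\pi(\bar x)v-v\|^2\le n\sum_i\|\pm\pi(x_i)v-v\|^2$. So (\ref{eq:cond}) gives, for $n\ge2$,
$$|m_n-(\pm1)^ne_n|\le n^2\epsilon^n\cdot\frac1{2q}\sum_{s\in S}\|\pm\pi(s)v-v\|^2=n^2\epsilon^n(1\mp e_1).$$
Since $P(z_0)=0$, it follows that
\begin{equation}\label{eq:dirichlet}
P_v(\pm z_0)=\sum_{n\ge1}z_0^n\big(m_n-(\pm1)^ne_n\big)\ge\tfrac12(1\mp e_1).
\end{equation}

Now let $|z|\le z_0$. If $|e_1|\le1/2$, then $|P_v(z)|\ge1/4$.

If $e_1>1/2$, write $P_v(z)=P_v(z_0)+(z_0-z)Q_v(z)$, where $Q_v(z)=e_1+O(\epsilon^2)$. The first summand is nonnegative. The second has argument at most $3\pi/4$ in absolute value, and modulus at least $|z-z_0|/4$. So $|P_v(z)|$ is at least an absolute constant times $P_v(z_0)+|z-z_0|$, and (\ref{eq:dirichlet}) gives the claim.

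If $e_1<-1/2$, the same argument at $-z_0$ bounds $|P_v(z)|$ below by an absolute constant times $1+e_1$. Let $s_1\cdots s_k$ be a word of odd length with value $e$. Then
$$2\le\sum_{i=1}^k\|\pi(s_i)v+v\|\le k\sqrt{2q(1+e_1)},$$
so $1+e_1$ is bounded below in terms of $S$.
\end{proof}

An operator $T$ with $|\langle Tv,v\rangle|\ge c\|v\|^2$ for all $v$ is invertible, with $\|T^{-1}\|\le1/c$. So $\|\pi(\cE(z))^{-1}\|\le(c_S|z-z_0|)^{-1}$ for $|z|<z_0$. On this disc (\ref{eq:series}) holds as an identity between convergent series.

Let $f=\pi(\cE(z_0))h$ for some vector $h$. Then
$$\pi(\cE(z))^{-1}f=h+\pi(\cE(z))^{-1}\pi\big(\cE(z_0)-\cE(z)\big)h$$
is bounded on $|z|<z_0$. Parseval's identity and (\ref{eq:growth}) give
\begin{equation}\label{eq:square}
\sum_n\|\pi(\sigma_n)f\|^2<\infty .
\end{equation}
The operator $\pi(\cE(z_0))$ is self-adjoint. By (\ref{eq:dirichlet}) and the equation $P(z_0)=0$, its kernel is exactly the space of invariant vectors. So (\ref{eq:square}) holds for a dense set of $f$ in the orthogonal complement of that space. In particular $\pi(\sigma_n)\to P_\pi$ strongly.

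Suppose that $\pi$ has a spectral gap $\gamma$, and restrict it to this complement. By Lemma \ref{lem:resolvent}, $|P_v(z)|\ge c_S\gamma$ for $|z|\le z_0$. Since $|P_v'|\le2$ on $|z|\le2$, the operators $\pi(\cE(z))^{-1}$ are holomorphic and bounded on a strictly larger disc. The disc and the bound depend only on $S$ and $\gamma$. Cauchy's estimate now completes the proof of statement 2.

The operator $\pi_X(\sigma_n)-\EE[\,\cdot\,|\Gamma]$ has norm at most $2$ on $L^1$ and on $L^\infty$. By interpolation, its norm on $L^p$ decays exponentially when $L^2(X,\mu)$ has a spectral gap. Summing over $n$ gives statement 4.

\subsubsection{Safe words and a martingale}

Call a nonempty word $y$ {\em risky} if
$$\sum_{y'}\lambda^{-|y'|}>2^{-|y|}/8,$$
where the sum is over the nonempty words $y'$ such that $yy'$ is critical. There are at most $(2\delta\lambda)^n$ critical words of length $n$. So the number of risky words of length $m$ is at most
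\begin{equation}\label{eq:risky}
8\cdot2^m\sum_{n>m}(2\delta\lambda)^n\lambda^{m-n}\le(4\delta\lambda)^m .
\end{equation}
A geodesic word is {\em safe} if none of its suffixes is risky. Let $G_t\subset S_t$ be the set of values of safe words of length $t$; in particular $G_0=\{e\}$.

By (\ref{eq:growth}), the proportion of words in $\cL_M$ which begin with a given word $y'$ is at most $2\lambda^{-|y'|}$. Hence, if $u$ is safe, the hypothesis of Lemma \ref{lem:critical}(2) fails for a proportion at most $2\sum_{m\ge1}2^{-m}/8=1/4$ of the words $\eta\in\cL_M$. Consequently, for $g,g'\in G_t$ and any $M$,
\begin{equation}\label{eq:follow}
\text{$\nf(g)\eta$ and $\nf(g')\eta$ are both normal for at least half of the $\eta\in\cL_M$.}
\end{equation}

\begin{lemma}\label{lem:rota}
Let $R_tf=\lambda^{-2t}\sum_{g,g'\in G_t}f\circ(gg'^{-1})^{-1}$. For $1<p<\infty$ and $f\ge0$,
$$\Big\|\sup_{t\ge0}R_tf\Big\|_p\le\frac{8p}{p-1}\|f\|_p .$$
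\end{lemma}

\begin{proof}
Fix $M$, give $\cL_M\times X$ the product of the uniform measure and $\mu$, and let $F(x,\xi)=f(\xi)$. For $t\le M$ let $\cB_t$ be the $\sigma$-algebra generated by the map
$$(x,\xi)\mapsto\big(x_{t+1}\cdots x_M,\ (\overline{x_1\cdots x_t})^{-1}\xi\big).$$
These $\sigma$-algebras decrease with $t$.

Write $x=\nf(g)\eta$ with $g\in S_t$. Since the action preserves $\mu$, the conditional expectation $\EE[F|\cB_t](x,\xi)$ is the average of $f(g'g^{-1}\xi)$ over those $g'\in S_t$ for which $\nf(g')\eta$ is normal. There are at most $|S_t|$ such $g'$. By (\ref{eq:follow}) and (\ref{eq:growth}),
$$\frac1{|\cL_M|}\sum_{x\in\cL_M}\EE[F|\cB_t](x,\xi)\ge\frac{|S_{M-t}|}{2|S_M||S_t|}\sum_{g,g'\in G_t}f(g'g^{-1}\xi)\ge\frac18R_tf(\xi).$$
Apply Doob's inequality to $\max_{t\le M}\EE[F|\cB_t]$, average over $x$, and let $M\to\infty$.
\end{proof}

\subsubsection{The maximal inequality}

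Let $x\in\cL_n$. A {\em safe cut} of $x$ is an integer $1\le t\le n/2$ such that both $x_1\cdots x_t$ and $(x_{t+1}\cdots x_n)^{-1}$ are safe. Let $t(x)$ be the largest safe cut, or $0$ if there is none. Let $S_{n,k}$ be the set of $g\in S_n$ with $n-2t(\nf(g))=k$. For fixed $n$, these sets partition $S_n$.

Suppose that $g\in S_{n,k}$, and put $x=\nf(g)$ and $t=(n-k)/2$. A suffix of a safe word is safe, so $(x_{t+1}\cdots x_{2t})^{-1}$ is safe. Therefore $S_{n,k}\subset G_tG_t^{-1}S_k$, and for $f\ge0$,
$$\lambda^{-n}\pi_X(1_{S_{n,k}})f\le R_t\big(\lambda^{-k}\pi_X(1_{S_k})f\big).$$
By Lemma \ref{lem:rota} and (\ref{eq:growth}), for every $k$ and $1<p<\infty$,
\begin{equation}\label{eq:uniform}
\Big\|\sup_n\lambda^{-n}\pi_X(1_{S_{n,k}})f\Big\|_p\le\frac{16p}{p-1}\|f\|_p .
\end{equation}

Next we claim that
\begin{equation}\label{eq:small}
|S_{n,k}|\le4\cdot2^{-j}\lambda^n,\qquad\text{where } j=\lfloor k/2\rfloor .
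\end{equation}
We may assume that $j\ge1$. None of the $j$ integers $t+1,\dots,\lfloor n/2\rfloor$ is a safe cut of $x$. So each of them marks the right end of a risky subword, or the left end of a subword whose inverse is risky. At least $j/2$ of them are of the same kind. We treat the first kind, the second being symmetric.

Choose a risky subword ending at the rightmost of these cuts. Then choose one ending at the rightmost of them which lies at or before the left end of the subword just chosen, and so on. We obtain disjoint risky subwords, of lengths $m_1,\dots,m_r$ say, with $\sum m_i\ge j/2$. There are at most $2^j$ possibilities for the set of their right ends. The rest of $x$ consists of $r+1$ normal words. So by (\ref{eq:risky}) and (\ref{eq:growth}), the number of $x$ with given right ends and given lengths is at most
$$2^{r+1}\lambda^n(4\delta)^{\sum m_i}\le2\lambda^n(8\delta)^{j/4}\prod_{i=1}^r(8\delta)^{m_i/2}.$$
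For small $\delta$ we have $\sum_{m\ge1}(8\delta)^{m/2}\le1$ and $(8\delta)^{1/4}\le1/4$. Summing over the lengths, the right ends and the two kinds proves (\ref{eq:small}).

Now fix $1<r<p$. By H\"older's inequality and (\ref{eq:small}),
$$\lambda^{-n}\pi_X(1_{S_{n,k}})f\le\big(4\cdot2^{-\lfloor k/2\rfloor}\big)^{1-1/r}\big(\lambda^{-n}\pi_X(1_{S_{n,k}})f^r\big)^{1/r}.$$
Apply (\ref{eq:uniform}) to $f^r$ in $L^{p/r}$, and sum over $k$. This gives the strong $L^p$ maximal inequality for $\{\sigma_n\}$.

\subsubsection{Conclusion of the proof}

If $f\in L^2(X,\mu)$ satisfies (\ref{eq:square}), then $\pi_X(\sigma_n)f\to0$ almost everywhere. Such functions, together with the invariant ones, span a dense subspace of $L^2$. The maximal inequality in $L^2$ extends almost everywhere convergence to all of $L^2$, and in particular to bounded functions. The maximal inequality in $L^p$ then extends it to $L^p$. This proves statement 3.

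Finally, $\beta_n$ is a convex combination of $\sigma_0,\dots,\sigma_n$ in which $\sigma_k$ has weight at most $2\lambda^{k-n}$. So statements 2--4 pass from spheres to balls. \qed

\section{Ping-pong systems}\label{sec:pingpong}

\subsection{Statement of Theorem \ref{thm:pingpong}}

Let $T$ be a finite symmetric generating set of $\Gamma$, with $e\notin T$.

\begin{defn}\label{def:pingpong}
A {\em ping-pong system over $T$ with constant $C\ge1$} consists of a finite symmetric set $A\subset\Gamma\setminus(T\cup\{e\})$, a $\Gamma$-set $Y$, a point $y_0\in Y$, and pairwise disjoint sets $U_a\subset Y$ for $a\in A$, such that the following hold.
\begin{enumerate}
\item[(a)] For each $y\in Y$, we have $ay\in U_a$ for all but at most $C$ elements $a\in A$.
\item[(b)] For each $w\in\Gamma\setminus\{e\}$ there is a set $A(w)\subset A$ with at most $C$ elements such that $U_a\cap wU_b\ne\emptyset$ implies $a\in A(w)$ or $b\in A(w)$.
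\item[(c)] $asy_0\in U_a$ for all $a\in A$ and all $s\in A\cup T\cup\{e\}$ with $s\ne a^{-1}$.
\end{enumerate}
\end{defn}

The essential condition is (b), which concerns all elements of the group at once.

\begin{theorem}\label{thm:pingpong}
Given such a system, the generating set $S=T\cup A$ is $\delta$-sparse with
$$\delta=32\,(C+|T|)^2\,|S|^{-1/12}.$$
\end{theorem}

\subsection{Proof of Theorem \ref{thm:pingpong}}

Put $C_1=C+|T|$. Call a position $t$ in a word $x$ of length $n$ {\em good} if $x_t\in A$ and $\overline{x_t\cdots x_n}\,y_0\in U_{x_t}$, and {\em bad} otherwise. We use two facts.
\begin{itemize}
\item At a bad position there are at most $C_1$ choices for the letter, given the letters to its right. This follows from (a).
\item At a good position the letter is determined by the value of the word and the letters to its left. Indeed these determine the point $\overline{x_t\cdots x_n}\,y_0$, and the sets $U_a$ are disjoint.
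\end{itemize}

Fix $n\ge2$, $i$ and $s$. For each critical word $x$ of length $n$ with $x_i=s$, choose a geodesic $x'$ as in the definition. Its length $n'$ is at most $n$. Fix $n'$ and the sets of bad positions of both words; there are at most $8^n$ choices. Let $b$ be the number of bad positions of $x$ other than $i$, and $b'$ the number of bad positions of $x'$. We bound the number $\mathcal N$ of words $x$ with these data in three ways.

First, choosing the letters of $x$ from right to left gives
\begin{equation}\label{eq:first}
\mathcal N\le C_1^n\,q^{n-1-b}.
\end{equation}

Second, choose the letters of $x'$ from right to left. This determines $\bar x$, and we may then choose the letters of $x$ from left to right. Thus
\begin{equation}\label{eq:second}
\mathcal N\le C_1^n\,q^{n-b'+b}.
\end{equation}

Third, we reveal both words from left to right, one letter at a time, until $x$ is known. Suppose that $t<n$ letters of $x$ and $t'$ letters of $x'$ have been revealed. Then we know
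$$w=(\overline{x_1\cdots x_t})^{-1}\,\overline{x'_1\cdots x'_{t'}},$$
and since the two words have the same value,
\begin{equation}\label{eq:rung}
\overline{x_{t+1}\cdots x_n}\,y_0=w\,\overline{x'_{t'+1}\cdots x'_{n'}}\,y_0 .
\end{equation}
We apply the first of the following rules that is relevant.
\begin{enumerate}
\item If $t+1=i$, the next letter of $x$ is $s$.
\item If the next position of one of the two words is bad, reveal its letter. There are at most $q$ choices.
\item If $t'=n'$, then $wy_0\in U_{x_{t+1}}$ by (\ref{eq:rung}), which determines $x_{t+1}$.
\item Otherwise both next positions are good, and (\ref{eq:rung}) shows that $U_{x_{t+1}}$ meets $wU_{x'_{t'+1}}$. We check below that $w\ne e$. By (b), one of the two next letters lies in $A(w)$. Reveal which one, and reveal that letter. There are at most $2C$ choices.
\end{enumerate}
Suppose that $w=e$ in the last case. Then vertex number $t$ of $x$ lies on $x'$, so $t=0$. Also $x_{t+1}=x'_{t'+1}$, because the sets $U_a$ are disjoint. So the interior vertex $\bar x_1$ of $x$ lies on $x'$, a contradiction.

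The procedure has at most $2n$ steps, and the second rule is used at most $b+b'$ times. Hence
\begin{equation}\label{eq:third}
\mathcal N\le(2C_1)^{2n}\,q^{b+b'}.
\end{equation}
The geometric mean of (\ref{eq:first}), (\ref{eq:second}) and (\ref{eq:third}), with weights $\frac12,\frac14,\frac14$, gives
$$\mathcal N\le(2C_1)^{2n}q^{3n/4-1/2}.$$
For $n\ge3$ the exponent of $q$ is at most $n-1-n/12$.

Let $n=2$. If $b=1$, then (\ref{eq:first}) gives $\mathcal N\le C_1^2$. Suppose that $b=0$. The word $x'$ is a geodesic of length at most $2$, so by (c) its bad letters belong to $T$. The second rule therefore involves at most $|T|$ choices, and $\mathcal N\le(2C_1)^4$.

In all cases $\mathcal N\le(2C_1)^{2n}q^{n-1-n/12}$. Multiplying by $8^n$ completes the proof. \qed

\section{Linear groups}\label{sec:linear}

\subsection{Statement of Theorem \ref{thm:linear}}

\begin{theorem}\label{thm:linear}
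Let $\Gamma$ be as in Theorem \ref{thm:main}. There are a finite normal subgroup $Z$ and a constant $C$ with the following property. Over every finite symmetric generating set $T$ of $\Gamma/Z$ and for every $m\geq 1$, there is a ping-pong system with constant $C$ and $|A|=2m$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:linear}]
Choose $T\subset\Gamma/Z$ so that it contains the nontrivial images of the given finite set, and also three nontrivial elements with product $e$. For large $m$, Theorem \ref{thm:pingpong} shows that $T\cup A$ is $\delta_0$-sparse. So Theorem \ref{thm: sparse} applies to this generating set of $\Gamma/Z$.

Let $S$ consist of the preimage of $T\cup A$ together with $Z\setminus\{e\}$. For $n\ge2$, the sphere and the ball of radius $n$ in $\Gamma$ are the preimages of those in $\Gamma/Z$. Thus the averaging operators of $\Gamma$ are those of $\Gamma/Z$, applied after projecting onto the $Z$-invariant vectors or functions. All the conclusions follow.
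\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}

\subsubsection{Reduction to a semisimple group}

We may assume that $\Gamma$ is a matrix group over the algebraic closure $K$ of a finitely generated field. Let $\bG$ be its Zariski closure, and let $\bH$ be the adjoint group of the quotient of $\bG^\circ$ by its solvable radical. Then $\bH$ is a product of adjoint simple groups $\bH_i$.

The group $\Gamma$ acts on $\bH$ by conjugation. Let $Z$ be the kernel of this action. The intersection $Z\cap\bG^\circ$ is a solvable normal subgroup of $\Gamma$, so $Z$ is finite. From now on we replace $\Gamma$ by $\Gamma/Z$, a group of automorphisms of $\bH$. The image $\Gamma^0$ of $\Gamma\cap\bG^\circ$ is a finitely generated normal subgroup of finite index. It is a Zariski dense subgroup of $\bH$, and $\bH$ is nontrivial because $\Gamma$ is infinite. An automorphism of $\bH$ which fixes $\Gamma^0$ pointwise is trivial, so
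\begin{equation}\label{eq:centralizer}
\text{the centralizer of $\Gamma^0$ in $\Gamma$ is trivial.}
\end{equation}

\subsubsection{Absolute values}

Given an absolute value, we measure vectors and matrices by the largest absolute value of an entry. The next lemma compensates for the fact that $\Gamma$ need not be discrete.

\begin{lemma}\label{lem:places}
Let $\Lambda<SL_n(K)$ be finitely generated, infinite and irreducible. There are a finite nonempty set $\cV$ of absolute values on $K$ and a number $\epsilon>0$ such that
\begin{enumerate}
\item for each $v\in\cV$, some element of $\Lambda$ has an eigenvalue with $|\cdot|_v>1$;
\item if $g\in\Lambda$ and $\|g-1\|_v<\epsilon$ for all $v\in\cV$, then $g=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Burnside's theorem, $\Lambda$ contains a basis $g_1,\dots,g_{n^2}$ of $M_n(K)$. The forms $g\mapsto\tr(gg_r)$ are linear coordinates on $M_n(K)$. So the first property holds for every absolute value at which $\Lambda$ is unbounded.

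Let $F$ be the field generated by the entries of $\Lambda$. Absolute values of subfields of $F$ extend to $K$, and we fix such extensions. Choose a normal projective variety over the prime field with function field $F$. The entries of $\Lambda$ have poles along only finitely many prime divisors. Let $\cV$ be the set of divisorial absolute values at which $\Lambda$ is unbounded. The elements $g\in\Lambda$ with $\|g\|_v\le1$ for all $v\in\cV$ have poles of bounded order. Their entries therefore lie in one Riemann--Roch space $L\ni1$, which has finite dimension over the prime field.

If $\cV\ne\emptyset$, then each $v\in\cV$ takes only finitely many values on $L$. This gives the second property.

If $\cV=\emptyset$, then $\Lambda$ spans a finite dimensional algebra over the prime field. Since $\Lambda$ is infinite, that field is $\QQ$. The traces of elements of $\Lambda$ are then algebraic, so they lie in the algebraic closure $k$ of $\QQ$ in $F$, which is a number field. Hence the coordinates of elements of $\Lambda$ in the basis $(g_r)$ lie in $k$. By finite generation they lie in $\mathcal O_k[1/l]$ for some integer $l$. Redefine $\cV$ to be the set of places of $k$ dividing $l\infty$ at which $\Lambda$ is unbounded. A subset of $\mathcal O_k[1/l]$ which is bounded at all places dividing $l\infty$ is finite. So only finitely many elements of $\Lambda$ satisfy a given bound at all $v\in\cV$. This shows that $\cV\ne\emptyset$, and gives the second property.
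\end{proof}

\subsubsection{Contracting representations}

Fix a non-principal ultrafilter on the positive integers. The phrase ``almost all $N$'' and all limits refer to it. For an absolute value on $K$, the bounded sequences modulo the null sequences form a valued field $\widehat K\supset K$.

Given a sequence of nonzero vectors or matrices, divide each term by an entry of largest absolute value. The resulting sequence has a limit of norm one over $\widehat K$, which we call the {\em projective limit} and denote by $[\lim]$. It is well defined up to a scalar. If the product of two projective limits is nonzero, then it is the projective limit of the products.

\begin{lemma}\label{lem:family}
There are a finite $\Gamma$-set $J$ on which $\Gamma^0$ acts trivially, absolute values $|\cdot|_j$ on $K$ which are constant on $\Gamma$-orbits in $J$, and a linear action of $\Gamma$ on a space $\bigoplus_{j\in J}V_j$ with $wV_j=V_{wj}$, such that the following hold.
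\begin{enumerate}
\item The action of $\Gamma^0$ on $V_j$ is the restriction of an irreducible algebraic representation of $\bH$, of dimension $d_j\ge2$.
\item For each $j$ there is $g_j\in\Gamma^0$ such that $[\lim]\,g_j^N$ has rank one on $V_j$.
\item If $g_N\in\Gamma^0$ and $[\lim]\,g_N$ is scalar on every $V_j$, then $g_N=e$ for almost all $N$.
\end{enumerate}
Limits on $V_j$ are taken with respect to $|\cdot|_j$.
\end{lemma}

\begin{proof}
For each simple factor $\bH_i$ choose a nontrivial irreducible representation $\tau_i$. It is injective on points, because an adjoint simple group over an algebraically closed field is abstractly simple. Apply Lemma \ref{lem:places} to $\tau_i(\Gamma^0)$ to obtain a set $\cV_i$.

Let $v\in\cV_i$, and take $g\in\Gamma^0$ such that $\tau_i(g)$ has an eigenvalue with $|\cdot|_v>1$. Let $t$ be the semisimple part of the $\bH_i$-component of $g$. Choose a maximal torus containing $t$, and a system of simple roots with $|\alpha(t)|_v\ge1$ for every simple root $\alpha$. The inequality is strict for some $\alpha_0$. Let $\rho_{i,v}$ be an irreducible representation of $\bH_i$ whose highest weight is a positive multiple of the fundamental weight of $\alpha_0$. The highest weight has multiplicity one, and every other weight is obtained from it by subtracting $\alpha_0$ and further simple roots. So $\rho_{i,v}(g)$ has a simple eigenvalue which strictly dominates all the others. Its powers converge projectively to a projection of rank one.

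Suppose that $[\lim]\,\rho_{i,v}(g_N)$ is scalar. As the determinants equal $1$, the matrices $\rho_{i,v}(g_N)$ are bounded along the ultrafilter. A homomorphism of algebraic groups with finite kernel is a finite morphism. So each regular function on $\bH_i$ is integral over the ring generated by the entries of $\rho_{i,v}$, and is therefore bounded along $g_N$. Thus the $\bH_i$-components of $g_N$ have a limit in $\bH_i(\widehat K)$. This limit acts as a scalar, so it is trivial by simplicity. Hence $\|\tau_i(g_N)-1\|_v\to0$. If this holds for all $i$ and all $v\in\cV_i$, then Lemma \ref{lem:places} gives $g_N=e$ for almost all $N$.

Finally, induce each $\rho_{i,v}$ from $\Gamma^0$ to $\Gamma$, and give all the resulting summands the absolute value $v$. Each summand is the twist of $\rho_{i,v}$ by an algebraic automorphism of $\bH$ preserving $\Gamma^0$. So it has the first two properties.
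\end{proof}

We write $\widehat V_j$ for the extension of $V_j$ to the field $\widehat K$ defined by $|\cdot|_j$. By Burnside's theorem, $\Gamma^0$ spans $\operatorname{End}(\widehat V_j)$. Put $d=\max d_j$ and $Y=\prod_j\mathbb P(V_j)$. This is a $\Gamma$-set, and we fix any point $y_0\in Y$.

A property of tuples in $(\Gamma^0)^r$ is {\em generic} if it holds outside a proper Zariski closed subset of $\bH^r$. Since $\bH$ is connected and $\Gamma^0$ is Zariski dense, finitely many generic properties can be satisfied simultaneously. A regular function on $\bH^r$ with coefficients in one of the fields $\widehat K$ is generically nonzero, unless it vanishes on all of $(\Gamma^0)^r$. This is seen by expanding its coefficients in a basis of $\widehat K$ over $K$.

\subsubsection{Construction of the generators}

Enumerate $J=\{1,\dots,r\}$ and put
$$\theta_N=g_1^Nk_1g_2^Nk_2\cdots k_{r-1}g_r^N,\qquad\gamma_N=\theta_Nk\theta_N^{-1},$$
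where $k_1,\dots,k_{r-1}$ and then $k$ are generic elements of $\Gamma^0$. If $M,M'$ are nonzero endomorphisms of $\widehat V_j$, then $MhM'\ne0$ for generic $h$. So on each $V_j$, the projective limit of $\theta_N$ is the product of those of its factors, and it has rank one. Let $p_j\in\widehat V_j$ span its image. For the same reason there are nonzero linear forms $\phi_j^\pm$ such that
$$[\lim]\,\gamma_N^{\pm1}=p_j\otimes\phi_j^\pm\quad\text{on }V_j .$$

Let $\alpha$ range over $\{\pm1,\dots,\pm m\}$. For elements $h_\alpha\in\Gamma^0$ to be chosen, define
$$a_\alpha=h_\alpha\,\gamma_N^{\operatorname{sgn}\alpha}\,h_{-\alpha}^{-1}.$$
We suppress the dependence on $N$. Then $a_{-\alpha}=a_\alpha^{-1}$, and on $V_j$,
$$[\lim]\,a_\alpha=h_\alpha p_j\otimes\Phi_{\alpha,j},\qquad\text{where}\quad\Phi_{\alpha,j}=\phi_j^{\operatorname{sgn}\alpha}\circ h_{-\alpha}^{-1}.$$
We choose the $h_\alpha$, independently of $N$, so that the following hold for every $j$.
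\begin{enumerate}
\item[(G1)] The lines spanned by the vectors $h_\alpha p_j$ are distinct, and any $d_j$ of the forms $\Phi_{\alpha,j}$ are linearly independent.
\item[(G2)] $\Phi_{\alpha,j}(h_\beta p_j)\ne0$ for $\beta\ne-\alpha$. Also $\Phi_{\alpha,j}$ does not vanish on the $j$-th component of $sy_0$, for $s\in T\cup\{e\}$.
\item[(G3)] Let $j'$ lie in the orbit of $j$, and let $W:\widehat V_j\to\widehat V_{j'}$ be linear.
\begin{enumerate}
\item[(i)] If $Wh_\beta p_j\wedge h_\alpha p_{j'}=0$ for $d^2$ pairs $(\alpha,\beta)$ whose $2d^2$ indices are all distinct, then $W=0$.
\item[(ii)] If $Wh_\alpha p_j\wedge h_\alpha p_{j'}=0$ for $d^2$ distinct indices $\alpha$, then $Whp_j\wedge hp_{j'}=0$ for all $h\in\Gamma^0$.
\end{enumerate}
\end{enumerate}

These conditions are generic. For (G1) and (G2), this is because the orbit of a nonzero vector or form spans. For (G3), consider a family of linear conditions on $W$ which depend regularly on a parameter. The space of maps $W$ has dimension at most $d^2$. Choosing parameters one at a time so as to lower the dimension of the solution space, we find $d^2$ of the conditions which imply all the others. This is a maximal rank condition, so it holds for generic $d^2$-tuples of parameters. Taking the parameter to be $h$ gives (ii). Taking it to be a pair $(h,h')$ gives (i): if $Whp_j\wedge h'p_{j'}=0$ for all $h,h'$, then $W=0$, since both orbits span and $d_{j'}\ge2$.

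Let $A=\{a_\alpha\}$. For a small $\eta>0$, independent of $N$, let $U_\alpha$ be the set of points $a_\alpha y$, where $y=([y_j])\in Y$ satisfies
\begin{equation}\label{eq:cone}
\|a_\alpha y_j\|\ge\eta\,\|a_\alpha|_{V_j}\|\,\|y_j\|\qquad\text{for all }j.
\end{equation}
Passing to the limit in (\ref{eq:cone}) shows that
\begin{equation}\label{eq:shrink}
\text{every sequence of points $y^{(N)}\in U_\alpha$ has projective limit $([h_\alpha p_j])_j$.}
\end{equation}
By (G1), for almost all $N$ the sets $U_\alpha$ are pairwise disjoint, and the $a_\alpha$ are distinct and lie outside $T\cup\{e\}$. We show that they form a ping-pong system for almost all $N$, with
$$C=\max\Big(\sum_jd_j,\ 8d^2\Big).$$

\subsubsection{Conditions (a) and (c)}

Let $I$ be a set of $d_j$ indices. By (G1), the linear map $y\mapsto(([\lim]\,a_\alpha)y)_{\alpha\in I}$ on $\widehat V_j$ is injective, hence bounded below. Take $\eta$ smaller than all of these finitely many lower bounds. Then for almost all $N$, no nonzero vector of $V_j$ violates the inequality in (\ref{eq:cone}) for $d_j$ different indices. Indeed, the projective limit of such vectors would contradict the choice of $\eta$. This proves (a).

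By (G2), the projective limit of $a_\beta y_0$ is $([h_\beta p_j])_j$. So for $s\in A\cup T\cup\{e\}$ with $s\ne a_{-\alpha}$, no component of the projective limit of $sy_0$ is annihilated by $[\lim]\,a_\alpha$, again by (G2). Decreasing $\eta$ if necessary, we obtain (c).

\subsubsection{Condition (b)}

For $w\in\Gamma$, consider the bipartite graph on two copies of the index set in which $(\alpha,\beta)$ is an edge when $U_\alpha\cap wU_\beta\ne\emptyset$. The endpoints of a maximal matching meet every edge. So if (b) fails for $w$, this graph has a matching with $4d^2$ edges.

Suppose that this happens for some $w_N\ne e$, for almost all $N$. We may assume that the matching and the coset $w_N\Gamma^0$ do not depend on $N$. Write $j'=w_Nj$, and let $W_j:\widehat V_j\to\widehat V_{j'}$ be the projective limit of the restrictions of $w_N$. Then $W_j\ne0$. By (\ref{eq:shrink}),
$$W_jh_\beta p_j\wedge h_\alpha p_{j'}=0$$
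for every $j$ and every edge $(\alpha,\beta)$ of the matching.

Each edge with $\alpha\ne\beta$ shares an index with at most two other edges of the matching. If there were $3d^2$ such edges, we could select $d^2$ of them with all indices distinct, and (G3)(i) would give $W_j=0$. So at least $d^2$ edges have $\alpha=\beta$. By (G3)(ii),
$$W_jhp_j\wedge hp_{j'}=0\qquad\text{for all }h\in\Gamma^0\text{ and all }j.$$
For generic $h$ the vector $W_jhp_j$ is nonzero, and the vectors $hp_{j'}$ with $h$ generic span $\widehat V_{j'}$. Hence $W_j$ is invertible, and it maps the line $[hp_j]$ to the line $[hp_{j'}]$ for every $h\in\Gamma^0$.

Let $g\in\Gamma^0$. The map $g^{-1}W_j^{-1}gW_j$ preserves each line $[hp_j]$. So the orbit of $p_j$ lies in the union of the finitely many eigenspaces of this map. As $\Gamma^0$ is irreducible in the Zariski topology, the orbit lies in a single eigenspace, and the map is scalar. But this map is the projective limit on $V_j$ of the commutators $g^{-1}w_N^{-1}gw_N\in\Gamma^0$. By Lemma \ref{lem:family}(3), $w_N$ commutes with $g$ for almost all $N$.

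Applying this to a finite generating set of $\Gamma^0$ and using (\ref{eq:centralizer}), we conclude that $w_N=e$ for almost all $N$. This contradiction proves (b), and with it Theorem \ref{thm:linear}. \qed

\section{Some examples}\label{sec:examples}

\subsection{Lattices}

Let $\Gamma$ be a lattice in a nontrivial connected linear semisimple Lie group without compact factors. It is finitely generated, and by the Borel density theorem its solvable normal subgroups are finite. So Theorem \ref{thm:main} applies to $\Gamma$, whether or not it is uniform or irreducible. It applies equally to finitely generated Zariski dense subgroups of infinite covolume.

If $\Gamma$ has property (T), for instance if $\Gamma=SL_d(\ZZ)$ with $d\ge3$, then the exponential rate is the same in all actions. Applying statement 2 to $\ell^2(\Gamma/H)$ gives the following counting result. There are $C$ and $\theta<1$ such that, for every subgroup $H<\Gamma$ and every $g\in\Gamma$,
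$$\left|\frac{|S_n\cap gH|}{|S_n|}-\frac1{[\Gamma:H]}\right|\le C\theta^n,$$
with the convention $1/\infty=0$. Thus the spheres equidistribute in all finite quotients at one rate. Moreover, the subgroups of infinite index have exponential growth rates bounded away from that of $\Gamma$.

\subsection{Dense subgroups of compact groups}

Let $\Gamma$ be a finitely generated dense subgroup of a nontrivial compact connected semisimple Lie group $G$, for example $SO(3)$. The closure of a solvable normal subgroup of $\Gamma$ is solvable and normal in $G$, hence finite. So Theorem \ref{thm:main} applies, although $\Gamma$ need be neither free nor hyperbolic.

Let $X$ be a homogeneous space of $G$. By the Peter--Weyl theorem, the finite dimensional invariant subspaces have dense union in $C(X)$. On each of them, statement 2 gives convergence in every norm. Hence $\pi_X(\sigma_n)f\to\int f\,d\mu$ uniformly for every continuous $f$. This is equidistribution in the sense of Arnold and Krylov \cite{AK}, for spheres in the group itself.

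\subsection{The role of the generating set}\label{sec:choice}

The group $\Gamma=\FF_2\times\FF_3$ satisfies the hypothesis of Theorem \ref{thm:main}. Take as generators the free generators of the two factors and their inverses. Then $|S_n|$ is comparable to $\sum_{k\le n}3^k5^{n-k}$, and hence to $5^n$. So the measures $\sigma_n$ and $\beta_n$ give the subgroup $\{e\}\times\FF_3$ a mass which is bounded below.

Let $\Gamma$ act through its first factor on a Bernoulli shift of $\FF_2$, and let $f\neq0$ be a bounded function of one coordinate with mean zero. Then $\langle\pi_X(\sigma_n)f,f\rangle$ and $\langle\pi_X(\beta_n)f,f\rangle$ stay bounded away from zero. So even the mean ergodic theorem fails for this word metric, along every subsequence of radii. Theorem \ref{thm:main} says that adding finitely many generators repairs it, for all actions at once.

\end{document}
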